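# Integral Banach–Colmez spaces and geometric syntomic cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nizioł proved that geometric syntomic cohomology with $\mathbf Q_p$-coefficients is a Banach–Colmez space. We prove the corresponding theorem with $\mathbf Z_p$- and $\mathbf Z/p^n$-coefficients for proper smooth or semistable formal schemes over $\mathcal O_C$, for every prime, dimension and twist. Modulo $p$, each cohomology space is $(\mathcal O^+/p)^t$ up to finite groups. For good reduction we compute $t$ from the special fibre.

## 1. Introduction

Let $C$ be a complete algebraically closed extension of $\mathbf Q_p$ with residue field $k$. A *sheaf* means a sheaf of $\mathbf Z_p$-modules for the v-topology on affinoid perfectoid spaces over $C$. We identify a finitely generated $\mathbf Z_p$-module $\Gamma$ with the sheaf $S\mapsto C^0(|S|,\Gamma)$, and call such sheaves *constant*.

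Banach–Colmez (BC) spaces form the smallest class of sheaves that contains $\mathbf Q_p$ and $\mathcal O$ and is closed under kernels, cokernels and extensions [Co, LB]. They have an additive dimension. By Colmez's presentations, each has a finite filtration with graded pieces $\mathbf Q_p$ or $\mathcal O/V$, where $V\subset C$ is a finite-dimensional $\mathbf Q_p$-subspace.

### Previous results

Nizioł [Ni, Thm 1.2] showed that rational geometric syntomic cohomology lifts to BC spaces, and that the kernel of the period map is the identity component. She treats algebraic varieties and gives an analogue for proper semistable formal schemes. Colmez–Nizioł [CN] extended the theory to analytic spaces. Bosco [Bo] proved a Fargues–Fontaine variant for all proper rigid spaces. Li–Nizioł–Reinecke–Zavyalov [LNRZ] obtain BC structures on the cohomology of $\mathbf Q_p$-local systems. All these results invert $p$.

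Integral syntomic cohomology was defined in [BMS2]. Its description by Ext groups, the integral form of [Ni, Thm 1.1], is known [Bh]. Over $k$ its structure is given by Illusie–Raynaud [IR].

Over $\mathcal O_C$, Bloch–Kato [BK] computed the cohomology of nearby cycles for ordinary reduction. The relevance of the Hodge–Witt condition appears in [Ka], for dimension small relative to $p$. Ambrosi–Newton–Pagano [ANP] study an edge map of the mod $p$ nearby cycles spectral sequence, and Yang [Ya] compares Hodge and Hodge–Witt polygons under specialization. I know of no earlier structure theorem for the integral or torsion groups over $\mathcal O_C$ in general.

### New results

**Definition.** An *integral BC space* is a sheaf with a finite filtration whose graded pieces have one of these forms:

* (a) a constant sheaf;
* (b) $\mathcal O^+/\Gamma$, with $\Gamma\subset\mathcal O_C$ a finitely generated $\mathbf Z_p$-module;
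* (c) $(\mathcal O^+/p)/\Gamma$, with $\Gamma\subset\mathcal O_C/p$ a finite group.

It is a *torsion space* if it has such a filtration with only finite groups and pieces (c). A sheaf $W$ has *size* $t$ if there is an exact sequence
$$0\to\Gamma_1\to(\mathcal O^+/p)^t\to W\to\Gamma_2\to0$$
with $\Gamma_1,\Gamma_2$ finite. Such a sheaf is a torsion space.

**Theorem A.** Integral BC spaces form the smallest class of sheaves that contains $\mathbf Z_p$ and $\mathcal O^+$ and is closed under kernels, cokernels and extensions. On this abelian category $W\mapsto W(C)$ is exact and faithful. For each object $W$:

1. $W[1/p]$ is a BC space and $W[p^\infty]$ is a torsion space.
2. $W$ has a largest constant quotient $\pi_0(W)$.
3. The size of $W$, if it has one, is unique.

Let $X$ be a proper $p$-adic formal scheme over $\mathcal O_C$ that is smooth, or semistable in the sense of [CK, §1.5]. In the second case $C$ is the completed algebraic closure of $W(k)[1/p]$. Fix $r\ge0$. The syntomic groups $H^i(X,\mathbf Z_p(r))$ and $H^i(X,\mathbf Z/p^n(r))$ are defined by the Nygaard filtration on $A_{\inf}$-cohomology (§4). Write $x_+=\max(x,0)$.

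**Theorem B.** There is a bounded complex of sheaves $\mathbb K(X,r)$, functorial in $X$, with the following properties.

1. The cohomology sheaves of $\mathbb K(X,r)$ and $\mathbb K(X,r)/p^n$ are integral BC spaces. Their $C$-points are $H^i(X,\mathbf Z_p(r))$ and $H^i(X,\mathbf Z/p^n(r))$.
2. The sheaf $\mathcal H^i(\mathbb K(X,r)/p)$ has a size, denoted $t^i(r)$.
3. The period map lifts to sheaves. It induces a map $\pi_0\mathcal H^i(\mathbb K(X,r))\to H^i_{\text{ét}}(X_C,\mathbf Z_p(r))$ with finite kernel.
4. The BC space $\mathcal H^{n+1}(\mathbb K(X,r))[1/p]$ has dimension
$$\sum_b(r-b)_+\,h^{b,n-b}(X_C)-\sum_\lambda(r-\lambda)_+ .$$
Here $\lambda$ runs, with multiplicity, over the slopes of the (log) crystalline $H^n$ of $X_k$. If $X$ comes from a proper strictly semistable formal scheme over a discrete valuation ring as in [Ni], this space is isomorphic to Nizioł's.

Parts 1–3 are new. Part 4 says that inverting $p$ recovers the known theory. Unlike the rational theorem, Theorem B requires a proper model.

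Now let $X$ be smooth. By [IR, IV.3.3], $H^{i-r}(X_k,W\Omega^r_{\log})$ is the group of points of a perfect pro-algebraic group. This group is an extension of a finitely generated $\mathbf Z_p$-module by a connected unipotent group $U^i(r)$. The dimension of $U^i(r)$ is the domino number $T^{r-1,i-r}$. The variety $X_k$ is *Hodge–Witt* if and only if all domino numbers vanish [IR, IV.4]. Let $\psi:X_{C,\text{ét}}\to X_{k,\text{ét}}$ be the nearby cycles map, and put $t^i(-1)=0$.

**Theorem C.** If $X$ is smooth, then
$$t^i(r)=\dim\,U^i(r)/pU^i(r).$$
Moreover, $H^a(X_k,R^b\psi_*\mathbf Z/p)$ is the group of $C$-points of a natural sheaf of size $t^{a+b}(b)+t^{a+b+1}(b-1)$.

**Corollary D.** For smooth $X$, the group $H^i(X,\mathbf Z/p(r))$ is finite if and only if $T^{r-1,i-r}(X_k)=0$. The following are equivalent:

1. $X_k$ is Hodge–Witt.
2. Every $H^i(X,\mathbf Z_p(r))$ is finitely generated over $\mathbf Z_p$.
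3. Every $H^a(X_k,R^b\psi_*\mathbf Z/p)$ is finite.

### Notation

Let $L=C^\flat$, with valuation ring $O$ and maximal ideal $\mathfrak m$. Choose $\varpi\in O$ with $\varpi^\sharp=p$. Put
$$A=W(O),\qquad \mu=[\varepsilon]-1,\qquad \xi=\mu/\varphi^{-1}(\mu),\qquad \tilde\xi=\varphi(\xi).$$
Let $\mathbb D=\mathcal O^{\flat+}$, which is the perfectoid closed unit disc, and let $\mathbb A=W(\mathbb D)$. Both are represented by affinoid perfectoid spaces, and $\mathbb D/\varpi\mathbb D=\mathcal O^+/p$. Reduction of a complex modulo an element is always derived.

## 2. Additive polynomials on the disc

The ring $R=O[F^{\pm1}]$, with $Fa=a^pF$, acts on $\mathbb D$. Call an element of $R$ *primitive* if one of its coefficients is a unit. Since $k[F^{\pm1}]$ is a domain, the primitive elements form a multiplicative set $\Sigma$. Every nonzero element of $R$ is $\lambda s$ with $0\ne\lambda\in O$ and $s\in\Sigma$.

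Subsheaves of finite constant sheaves are constant, because every nonempty affinoid perfectoid space covers $\operatorname{Spa}C$.

**Lemma 2.1.**

1. Each $s\in\Sigma$ is surjective on $\mathbb D$ with finite kernel. Thus $\lambda s$ has finite kernel and image $\lambda\mathbb D$.
2. If $G\subset O$ is a finite subgroup and $\lambda\ne0$, then $\mathbb D/(G+\lambda\mathbb D)\cong\mathbb D/\lambda'\mathbb D$ for some $\lambda'\ne0$.
3. The sheaves of type (c) are exactly the $\mathbb D/\lambda\mathbb D$ with $0\ne\lambda\in\mathfrak m$.

*Proof.* (1) After multiplication by a power of $F$, the element $s$ is a separable additive polynomial $s(T)$. So its kernel is finite.

It remains to show that $s:\mathbb D\to\mathbb D$ is surjective on points, since it is then a v-cover. Let $V\supset O$ be a valuation ring with algebraically closed fraction field, and let $y\in V$. By Gauss's lemma, $s(T)-y$ is a product of linear polynomials over $V$. Its reduction is nonconstant, so one factor has unit leading coefficient. This gives a root in $V$.

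(2) Apply $s=\prod_{g\in G}(T-g)$, and write $s\lambda=\lambda's'$ with $s'\in\Sigma$.

(3) One inclusion follows from the proof of (2). Conversely, given $\lambda$, choose $\varpi'=\varpi^{1/p^j}$ dividing $\lambda$. Frobenius identifies $\mathbb D/\varpi'\mathbb D$ with $\mathcal O^+/p$. For large $m$, the primitive element $s=F^m+\lambda/\varpi'$ satisfies $s\varpi'\in\lambda\Sigma$. By (1), it induces a surjection $\mathbb D/\varpi'\mathbb D\to\mathbb D/\lambda\mathbb D$ with finite kernel. ∎

The ring $L[F^{\pm1}]$ is a left and right principal ideal domain. Let $E$ be its skew field of fractions.

**Lemma 2.2.** The set $\Sigma$ satisfies both Ore conditions. For each $f\in E^\times$, either $f$ or $f^{-1}$ lies in the localization $R_\Sigma$. Every matrix over $R_\Sigma$ can be diagonalized by elementary operations.

*Proof.* A pair of nonzero elements of $L[F^{\pm1}]$ can be multiplied on the left by a scalar so that both lie in $R$ and one is primitive. The same is true on the right: a scalar $c$ multiplies the coefficient of $F^j$ by $c^{p^j}$, and $|L^\times|$ is divisible.

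Given $0\ne a\in R$ and $s\in\Sigma$, choose a nonzero relation $s'a=a's$, and normalize $(s',a')$ on the left. Reduction modulo $\mathfrak m$ shows that $s'$ is primitive. The other Ore condition is symmetric. Writing $f=a^{-1}b$ and normalizing $(a,b)$ proves the second assertion.

Hence the principal left ideals of $R_\Sigma$ are totally ordered, and so are the principal right ideals. Diagonalization over such rings is classical (cf. [Wa]). We recall the proof, by induction on the number of rows.

We may assume that the first row is nonzero, and reduce it to $(b_1,0,\dots,0)$. Diagonalize the complementary block. Row $i$ now has an entry $b_i$ in the first column and at most one other nonzero entry $c_i$, which is alone in its column. Put $c_i=0$ if there is none. If $b_i\in c_iR_\Sigma$, clear $b_i$ by a column operation. For each remaining $b_i\ne0$ we have $c_i\in b_iR_\Sigma$.

Choose $i$ with $R_\Sigma b_i$ largest. Use $b_i$ to clear its column and then its row. Apply induction to the other rows. ∎

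For a complex $K$ of finite free right $R$-modules, write $K_k=K\otimes_R\mathbb G_{a,k}^{\rm perf}$. This is a complex of perfect algebraic groups over $k$.

**Proposition 2.3.** Let $K$ be a bounded complex of finite free right $R$-modules such that $K\otimes_RE$ is acyclic. Then there are integers $t_i\ge0$, almost all zero, such that $\mathcal H^i(K\otimes_R\mathbb D)$ has size $t_i$ and
$$\dim H^i(K_k)=t_i+t_{i+1}.$$

*Proof.* The lowest differential of $K\otimes R_\Sigma$ is injective. Diagonalize it, so that $de_j=f_ja_j$ with $a_j\neq0$. Then $df_j=0$, and these two-term complexes split off. By induction, $K\otimes R_\Sigma$ is a direct sum of two-term complexes of rank one.

Clear denominators, first in the $f_j$ and then in the $e_j$. This gives a chain map $K'\to K$ that is an isomorphism over $R_\Sigma$, where $K'$ is a direct sum of complexes $[R\xrightarrow{a}R]$ with $a\ne0$. Let $t_i$ count the summands in degrees $i-1,i$ for which $a$ is not primitive.

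Let $u$ be a component of $K'\to K$. Clearing denominators in $u^{-1}$ gives matrices $u',u''$ over $R$ such that $uu'$ and $u''u$ are primitive scalars. By Lemma 2.1, $K'\otimes\mathbb D\to K\otimes\mathbb D$ is termwise surjective with finite kernel. The induced maps on cohomology therefore have finite kernel and cokernel.

Again by Lemma 2.1, $\mathcal H^i(K'\otimes\mathbb D)$ is the sum of a finite group and $t_i$ sheaves of type (c). This proves the first assertion.

For the same reason, $K'_k\to K_k$ is termwise an isogeny. Over $k$, a primitive $a$ is an isogeny and a nonprimitive $a$ is zero. This gives the dimension formula. ∎

## 3. The category of integral BC spaces

We abbreviate quasi-compact and quasi-separated to qc and qs. A sheaf $W$ is qs exactly when $0\to W$ is a qc morphism. Both properties are stable under extensions. Quotients of qc sheaves are qc. A map from a qc sheaf to a qs sheaf is a qc morphism, so it has qc kernel. A qc subsheaf of an increasing union lies in one member of the union. In particular, BC spaces are qs, and integral BC spaces are qc and qs.

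A subsheaf of sets is *open* if its pullback to every affinoid perfectoid space is an open subspace. This can be checked v-locally [Sch, Prop. 10.11].

Call $W$ *universally open* if, for every $S$, each open subsheaf of $W\times S$ has open image in $S$. This holds for locally profinite sets. It holds for $\mathbb D$ and $\mathcal O$ because smooth morphisms are open [Sch, 23.11, 24.1, 24.4].

Universal openness passes to quotients and to open subsheaves. It also passes to an extension $W$ of $W''$ by $W'$, because $W\times S\to W''\times S$ is v-locally a projection with fibre $W'$. Hence BC spaces and torsion spaces are universally open.

Finally, the zero section of a torsion space is a qc open immersion. This holds for finite groups and for $\mathbb D/\lambda\mathbb D$, and it is stable under extensions.

**Lemma 3.1.** Let $W$ be a torsion space, and let $W'\subset W$ be qc and universally open. Then $W'$ and $W/W'$ are torsion spaces. Consequently, torsion spaces are closed under kernels, cokernels and extensions.

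*Proof.* We first show that a qc open subgroup $H\subset\mathbb D$ equals $G+\lambda\mathbb D$, with $G$ finite and $\lambda\ne0$. The set $H(L)$ is a finite union of pieces, each a closed disc minus finitely many open discs [FvdP, Ch. 2]. Each piece contains almost all residue classes of its closed disc.

Take a piece of largest radius $|\lambda|$. Differences of its elements fill out $\lambda O$, and every piece lies in a coset of $\lambda O$. Thus $H(L)=G+\lambda O$ with $G$ finite. A qc open subset is determined by its $L$-points, which proves the claim.

Next, $W'\to W$ is a qc open immersion. Indeed, for $w\in W(S)$, the locus where $w$ lies in $W'$ is the image of the open subsheaf $\{w'=w\}\subset W'\times S$.

Let $(W_j)$ be a defining filtration of $W$. By the preceding paragraph each $W_j$ is qc open in $W$. So $W'\cap W_j$ is qc and universally open, and so is its image in $W_j/W_{j-1}$. That image is therefore qc open.

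If $W_j/W_{j-1}=\mathbb D/\lambda_0\mathbb D$, the image is $(G+\lambda\mathbb D)/\lambda_0\mathbb D$. By Lemma 2.1, this sheaf and the quotient by it are torsion spaces. The case of a finite graded piece is clear. This proves the first assertion.

For a morphism of torsion spaces, the kernel is qc open in the source and the image is a quotient of the source. Both are qc and universally open, so the first assertion applies. ∎

**Proposition 3.2.** Let $\mathbb K$ be a bounded complex of sheaves with cohomology sheaves $\mathcal H^i$. Assume, for all $i$, that

* $\mathcal H^i$ is qc;
* $\mathcal H^i[1/p]$ is a BC space;
* $\mathcal H^i(\mathbb K/p)$ is a torsion space.

Then $\mathcal H^i$ is an integral BC space, and $\mathcal H^i[p^\infty]$ and $\mathcal H^i(\mathbb K/p^n)$ are torsion spaces.

*Proof.* The assertion about $\mathbb K/p^n$ follows from Lemma 3.1 by induction on $n$.

The sheaf $\mathcal H^i[p^\infty]$ is the kernel of $\mathcal H^i\to\mathcal H^i[1/p]$, so it is qc. Hence one power $p^c$ kills it for all $i$. It follows that the map
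$$\mathcal H^i(\mathbb K/p^{n+c})\to\mathcal H^i(\mathbb K/p^n)$$
has image $\mathcal H^i/p^n$ and cokernel $\mathcal H^{i+1}[p^n]$. These are therefore torsion spaces. So are $\mathcal H^i[p^\infty]$ and $\Lambda/p^n$, where $\Lambda=\mathcal H^i/\mathcal H^i[p^\infty]$.

The zero section of $\Lambda/p^n$ is open. Thus $\Lambda$ is open in each $p^{-n}\Lambda$, and hence in $\Lambda[1/p]$. It remains to prove the following claim.

*If $Y$ is a BC space and $\Lambda\subset Y$ is a qc open subsheaf with $\Lambda[1/p]=Y$, then $\Lambda$ is an integral BC space.*

Induct on the length of a filtration of $Y$. Choose $0\to Y'\to Y\to Y''\to0$ with $Y''=\mathbf Q_p$ or $\mathcal O/V$. The induction hypothesis applies to $\Lambda\cap Y'$.

The image $\Lambda''$ of $\Lambda$ in $Y''$ is qc and universally open. Put $\Lambda_0=\mathbf Z_p$ or $\mathcal O^+/(V\cap\mathcal O_C)$, respectively. By quasi-compactness,
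$$p^a\Lambda_0\subset\Lambda''\subset p^{-a}\Lambda_0$$
for some $a$. Lemma 3.1, applied inside the torsion space $p^{-a}\Lambda_0/p^a\Lambda_0$, shows that $\Lambda''/p^a\Lambda_0$ is a torsion space. Thus $\Lambda''$ and $\Lambda$ are integral BC spaces. ∎

**Proof of Theorem A.** By dévissage, an integral BC space satisfies the hypotheses of Proposition 3.2. Hence so does any two-term complex of integral BC spaces. This proves closure under kernels and cokernels, and also (1). Closure under extensions and minimality follow from the definition.

Let $C'/C$ be complete and algebraically closed. The sheaves $\mathbf F_p$ and $\mathcal O^+/p$ have no higher v-cohomology on $\operatorname{Spa}(C',\mathcal O_{C'})$, and their sections are $\mathbf F_p$ and $\mathcal O_{C'}/p$ ([Sch, §14]; [He, Cor. 2.15]). Taking extensions and inverse limits with surjective transition maps gives the same vanishing for $\mathbf Z_p$, $\mathcal O^+$, $\mathbb D$ and $\mathbb A$. It follows for all integral BC spaces.

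Thus $W\mapsto W(C')$ is exact. It is faithful because nonzero graded pieces have nonzero points. Also, if $W(C)$ is finitely generated, only pieces (a) can occur, and $W$ is the constant sheaf $W(C)$.

(2) Pieces (b) and (c) are quotients of connected discs, so they have no nonzero map to a constant sheaf. The number of generators of a constant quotient of $W$ is therefore bounded. These quotients form a cofiltered system, whose limit is consequently a finitely generated $\mathbf Z_p$-module. The image of $W$ in this limit is $\pi_0(W)$.

(3) Suppose $W$ has size $t$. Each point of $W(C')$ is the sum of a point of $W(C)$ and the image of some $y\in\mathcal O_{C'}^t$. It is therefore defined over a complete algebraically closed intermediate field whose residue field has transcendence degree at most $t$ over $k$.

This bound is sharp. Choose $y$ whose coordinates have algebraically independent residues. If its image in $W$ is defined over $C''$, then so is $y\bmod p$, because $\Gamma_1$ is constant. Thus $W$ determines $t$. ∎

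## 4. The syntomic complex

We use the following results of [BMS1] and, in the semistable case, [CK, Thms 2.3, 4.2, 4.11, 7.4 and §7.2].

**(F1)** The complex $A\Omega\in D(X_{\text{ét}},A)$ has a $\varphi$-semilinear isomorphism $\varphi:A\Omega\simeq L\eta_{\tilde\xi}A\Omega$. The sheaf $\mathcal H^b(A\Omega/\tilde\xi)$ is, up to a twist, the vector bundle of (log) $b$-forms.

**(F2)** The complex $M=R\Gamma(X,A\Omega)$ is perfect, and its cohomology groups are Breuil–Kisin–Fargues modules. In particular $H^n(M)[1/p]$ is free. The complex $M\otimes^LW(k)$ is (log) crystalline cohomology. There is a $\varphi$-equivariant isomorphism
$$M[1/\mu]\simeq R\Gamma_{\text{ét}}(X_C,\mathbf Z_p)\otimes A[1/\mu].$$

**(F3)** The group $H^n_{\text{ét}}(X_C,\mathbf Z_p)$ is finitely generated, of rank $\sum_bh^{b,n-b}(X_C)$ [BMS1, Thms 5.1, 13.3].

**(F4)** Finite projective $A[1/p]$-modules are free. Let $P$ be a perfect $A$-complex with all $H^n(P)[1/p]$ free. Then there is a functorial map from $H^n(P)$ to a finite free module $H^n(P)_{\rm free}$. Its kernel is killed by a power of $p$, and its cokernel by a power of $(p,\xi)$ [BMS1, 4.12, 4.13, 4.17].

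**(F5)** After choosing a section $W(k)\to A$, there is a $\varphi$-equivariant isomorphism $H^n(M)\otimes B^+_{\rm cris}\cong H^n_{\rm cris}\otimes_{W(k)}B^+_{\rm cris}$ [BMS1, 4.27].

Represent $A\Omega$ by a $\tilde\xi$-torsion-free complex $P$. The filtration $\tilde\xi^aP\cap\eta_{\tilde\xi}P$ has graded pieces $\tau^{\le a}(P/\tilde\xi)$ [BMS2, Prop. 5.8]. Transport it to $A\Omega$ by $\varphi$ and apply $R\Gamma$. The result is the Nygaard filtration $N^a$, with $N^0=M$.

There are maps
$$\beta:N^a\to M,\qquad \alpha_a=\varphi/\tilde\xi^a:N^a\to M,$$
respectively linear and $\varphi$-semilinear. By (F1), the graded pieces of $N^\bullet$ are perfect over $A/\xi$. Hence $N^a$ is perfect over $A$, and $\beta[1/\xi]$ is an isomorphism.

Define
$$\mathbb K(X,r)=\operatorname{fib}\bigl(\alpha_r\otimes\varphi-\beta\otimes1:\ N^r\otimes_A^L\mathbb A\to M\otimes^L_A\mathbb A\bigr).$$
It is represented by a bounded complex of finite powers of $\mathbb A$. Its complex of $C$-points is
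$$R\Gamma(X,\mathbf Z_p(r))=\operatorname{fib}(\alpha_r-\beta:N^r\to M).$$
For smooth $X$ this is the syntomic cohomology of [BMS2, §§9–10]. For semistable $X$ we take the same formula as the definition.

Dividing by $\mu^r$ turns the differential into $\varphi-1$. In this form, tensored with $\mathbf Z_p(r)$, the complex is independent of $\varepsilon$. Extending scalars from $\mathbb A$ to $W(\mathcal O^\flat)$, and using (F2) and the Artin–Schreier–Witt sequence, gives the period map
$$\rho:\mathbb K(X,r)\to R\Gamma_{\text{ét}}(X_C,\mathbf Z_p(r)).$$

**Lemma 4.1.** The map $\beta$ identifies $H^n(N^r)[1/p]$ with
$$\{y\in H^n(M)[1/p]:\ \varphi(y)\in\tilde\xi^rH^n(M)[1/p]\}.$$
This module is finite free. The quotient of $H^n(M)[1/p]$ by it is an iterated extension of $\sum_b(r-b)_+h^{b,n-b}$ copies of $A[1/p]/\xi$.

*Proof.* Invert $p$ throughout. By (F2) and (F3), the spectral sequence for the truncations of $A\Omega/\tilde\xi$ degenerates for dimension reasons. So $\alpha_a$ induces an injection
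$$H^n(\operatorname{gr}^aN)\hookrightarrow H^n(M)/\tilde\xi,$$
whose source has dimension $\sum_{b\le a}h^{b,n-b}$.

For $a>\dim X_C$, the map $\alpha_a$ is a quasi-isomorphism. Indeed, on cohomology sheaves it is the identity in degrees $i\le a$. In degrees $i>a$ it is induced by $\tilde\xi^{i-a}$, which is bijective on $\mathcal H^i(P)$ by (F1).

Suppose that $\alpha_{a+1}$ is injective on all cohomology groups. The restriction of $\alpha_a$ to $N^{a+1}$ is $\tilde\xi\alpha_{a+1}$. Hence the sequences
$$0\to H^n(N^{a+1})\to H^n(N^a)\to H^n(\operatorname{gr}^aN)\to0$$
are exact. The injection above now shows that $H^n(N^{a+1})=\alpha_a^{-1}(\tilde\xi H^n(M))$ and that $\alpha_a$ is injective.

Descending induction gives the description and the length. The quotient has a two-term finite free resolution. So $H^n(N^r)$ is finite projective, hence free. ∎

## 5. Inverting $p$

This section relates $\mathbb K(X,r)[1/p]$ to the usual period spaces. For good reduction, compare [AMMN, Thm 7.13]. We give a proof because we need the statement for sheaves.

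Put $x=[\varpi]$, so that $(\xi)=(p-x)$. For affinoid perfectoid $S$, let $A_S=\mathbb A(S)$, and let $A_S'$ be the $p$-adic completion of $A_S[x/p]$. Let $\mathbb B$ be the sheaf associated with $S\mapsto A'_S[1/p]$. This is $\mathbb B^+_{\max}$. It is a $B^+_{\rm cris}$-algebra with a Frobenius.

**Lemma 5.1.** Let $e\ge1$, and let $\alpha,\beta$ be $h\times h$ matrices over $A$, with $\beta$ invertible over $A[1/\xi]$. Then $\alpha\varphi^e-\beta$ has the same kernel and cokernel on $\mathbb A[1/p]^h$ as on $\mathbb B^h$.

*Proof.* Consider
$$Q=A_S[x/p]/A_S\ \subset\ A_S[1/px]/A_S[1/x].$$
Both $x$ and $\xi$ act bijectively on the larger module. Looking at the generators $(x/p)^n$ shows that $pQ=xQ$. The locally finite expansion
$$(p-x)^{-1}=-x^{-1}\sum_{n\ge0}(p/x)^n$$
then gives $\xi^{-1}Q\subset x^{-1}Q$.

Hence there is $c\ge0$ with $\beta^{-1}(x^jQ^h)\subset x^{j-c}Q^h$ for all $j$. For $j\ge 2c+1$, the operator $\Phi=\alpha\varphi^e\beta^{-1}$ satisfies
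$$\Phi(x^jQ^h)\subset x^{p^e(j-c)}Q^h\subset x^{j+1}Q^h.$$

The module $Z_m=p^{-m}A_S/A_S$ is $x$-adically complete, and
$$x^{j+m}Z_m\subset(x^jQ)[p^m]\subset x^jZ_m.$$
So $\sum_n\Phi^n$ converges on each $(x^jQ^h)[p^m]$, and $1-\Phi$ is bijective on $x^jQ^h$.

Fix $j=2c+1$. The complex $[\alpha\varphi^e-\beta:Q^h\to Q^h]$ thus has the acyclic subcomplex $[\beta^{-1}(x^jQ^h)\to x^jQ^h]$. The quotient is killed by $p^j$, since $x^jQ=p^jQ$. Its derived $p$-completion therefore vanishes after inverting $p$. That completion is the cone of the map between the complexes over $A_S$ and $A_S'$. ∎

We next recover a standard form of the fundamental exact sequence.

**Lemma 5.2.** The element $\tilde\xi$ is a unit of $\mathbb B$. If $D$ is an isocrystal over $k$ with slopes $\lambda$, then $\varphi/\tilde\xi^r-1$ is surjective on $D\otimes\mathbb B$. Its kernel is a BC space of dimension $\sum_\lambda(r-\lambda)_+$.

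*Proof.* Write $A'=A'_{\operatorname{Spa}C}$. For $n\ge1$, the element $\varphi^n(\xi)/p$ is a unit of $A'$, since $\varphi^n(p-x)/p\in1+pA'$. These units tend to $1$, because $\varphi^n(\xi)\equiv p\bmod\varphi^{n-1}(\mu)$ and $\varphi^{n-1}(\mu)\in p^nA'$. Using the unit $\prod_{n\ge1}\varphi^{en}(\xi)/p$, we see that $\varphi^e/\varphi^e(\xi)^a$ is conjugate to $\varphi^e/p^a$.

By Dieudonné–Manin, it now suffices to treat $\varphi^e/p^a-1$ on $\mathbb B$, where $a/e=r-\lambda$. If $a<0$, a geometric series inverts this operator. If $a\ge0$, factor
$$\varphi^e-\xi^a=\bigl(\varphi^e/\varphi^e(\xi)^a-1\bigr)\circ\xi^a.$$
Modulo $p$, the left side is a monic separable polynomial of degree $p^e$. So it is surjective on $\mathbb A$ with kernel $\mathbf Z_p^e$. By Lemma 5.1 it is surjective on $\mathbb B$ with kernel $\mathbf Q_p^e$.

Lemma 5.1 with $\alpha=0$ shows that $\xi^a$ is injective on $\mathbb B$ with cokernel $\mathbb A[1/p]/\xi^a$. Hence the first factor is surjective. Its kernel is an extension of $\mathbb A[1/p]/\xi^a$ by $\mathbf Q_p^e$, so it is a BC space of dimension $a$. ∎

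**Proposition 5.3.** There are maps of BC spaces $\gamma_n:P_n\to T_n$ and exact sequences
$$0\to\operatorname{coker}\gamma_{n-1}\to\mathcal H^n(\mathbb K(X,r))[1/p]\to\ker\gamma_n\to0.$$
Here $\dim P_n=\sum_\lambda(r-\lambda)_+$, and $T_n$ is an iterated extension of $\sum_b(r-b)_+h^{b,n-b}$ copies of $\mathcal O$. The period map embeds $\ker\gamma_n$ in $H^n_{\text{ét}}(X_C,\mathbf Q_p(r))$.

*Proof.* Use (F4) and Lemma 4.1 to form $N_n=H^n(N^r)_{\rm free}$ and $M_n=H^n(M)_{\rm free}$. The maps $\alpha_r,\beta$ extend to these modules, and $\beta[1/\xi]$ is invertible. Put
$$a_n=\alpha_r\otimes\varphi-\beta:\ N_n\otimes\mathbb A[1/p]\to M_n\otimes\mathbb A[1/p].$$
The cohomology modules of $N^r[1/p]$ and $M[1/p]$ are free. So $\mathcal H^n(\mathbb K(X,r))[1/p]$ is an extension of $\ker a_n$ by $\operatorname{coker}a_{n-1}$. The period map embeds $\ker a_n$ in étale cohomology, because $\mathbb A\subset W(\mathcal O^\flat)$.

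By Lemma 5.1 we may compute the kernel and cokernel of $a_n$ over $\mathbb B$. There
$$a_n=(\varphi/\tilde\xi^r-1)\circ\beta .$$
The map $\beta$ is injective with cokernel $T_n=(M_n/N_n)\otimes\mathbb A[1/p]$, which is described by Lemma 4.1. The first factor is surjective, and its kernel $P_n$ is described by (F5) and Lemma 5.2. The kernel–cokernel sequence of the composite is
$$0\to\ker a_n\to P_n\xrightarrow{\gamma_n}T_n\to\operatorname{coker}a_n\to0.\qquad∎$$

## 6. Proof of Theorem B

Write $\mathbb K=\mathbb K(X,r)$.

**Part 2.** Represent $N^r,M$ by bounded complexes of finite free modules and $\alpha_r,\beta$ by chain maps. Then $\mathbb K/p=K(r)\otimes_R\mathbb D$, where
$$K(r)=\operatorname{fib}(\alpha_r\otimes F-\beta\otimes1:\ N^r\otimes_AR\to M\otimes_AR).$$
The map $\beta$ is a quasi-isomorphism over $L$. On the cohomology over $L$, the displayed map is thus a square matrix $\alpha F-\beta$ with $\beta$ invertible. It is injective over $L[F^{\pm1}]$, as one sees from terms of lowest degree. It is therefore invertible over $E$. Hence $K(r)\otimes E$ is acyclic, and Proposition 2.3 applies.

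**Part 1.** The terms of $\mathbb K$ are qc and qs, so its cohomology sheaves are qc. Proposition 5.3 and Part 2 supply the other hypotheses of Proposition 3.2. Thus the cohomology sheaves of $\mathbb K$ and $\mathbb K/p^n$ are integral BC spaces. Both these sheaves and the terms of the complexes are acyclic on $\operatorname{Spa}C$, by the proof of Theorem A. So taking cohomology commutes with taking $C$-points.

**Part 3.** The target of $\rho$ has constant cohomology, so $\rho$ factors through $\pi_0=\pi_0\mathcal H^n(\mathbb K)$. The space $\operatorname{coker}\gamma_{n-1}$ is a quotient of $T_{n-1}$, so it has no nonzero map to $\mathbf Q_p$. Thus $\pi_0[1/p]$ is a quotient of $\ker\gamma_n$. Since $\ker\gamma_n$ embeds in étale cohomology, the map from $\pi_0$ is injective after inverting $p$. Its kernel is therefore finite.

**Part 4.** Each $\ker\gamma_n$ has dimension zero. Hence $\dim\mathcal H^{n+1}(\mathbb K)[1/p]=\dim T_n-\dim P_n$, which is the stated formula.

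Suppose $X$ is as in [Ni], and put $V=H^n_{\text{ét}}(X_C,\mathbf Q_p)$. The comparison theorems [CK, Thms 5.4, 6.6, 9.5] give, inside $V\otimes B_{\rm dR}$,
$$M_n\otimes B^+_{\rm cris}=(D_{\rm st}(V)\otimes B^+_{\rm st})^{N=0},\qquad M_n\otimes B^+_{\rm dR}=D_{\rm dR}(V)\otimes B^+_{\rm dR}.$$
The element $\mu$ is a unit at the prime $(\tilde\xi)$. So (F2) and Lemma 4.1 give
$$N_n\otimes B^+_{\rm dR}=(M_n\otimes B^+_{\rm dR})\cap(V\otimes\xi^rB^+_{\rm dR})=F^r(D_{\rm dR}(V)\otimes B^+_{\rm dR}).$$

Frobenius eigenspaces over $\mathbb B^+_{\max}$, $\mathbb B^+_{\rm cris}$ and $\mathbb B^+$ agree. Thus $\gamma_n$ is the map $\mathbb X^r_{\rm st}(D_{\rm st}V)\to\mathbb X^r_{\rm dR}(D_{\rm st}V)$ in Nizioł's fundamental exact sequence. Her space and ours are both extensions of $\ker\gamma_n$ by $\operatorname{coker}\gamma_{n-1}$. Both split, by lifting a $\mathbf Q_p$-basis of $\ker\gamma_n$. ∎

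## 7. Good reduction

**Proof of Theorem C.** Let $k'/k$ be algebraically closed. For smooth $X$, the Nygaard filtration commutes with the base change $A\to W(k')$, which sends $\tilde\xi$ to $p$. This follows from its prismatic description [BS, Thms 15.3, 17.2] by checking graded pieces. By [BMS2, §8], we obtain, functorially in $k'$,
$$H^i(K(r)_k)(k')=H^{i-r}(X_{k'},\Omega^r_{\log}).$$

The dimension of a perfect algebraic group is determined by its functor on algebraically closed fields: it is the largest transcendence degree needed to define a point. Put $g^i=\dim U^i(r)/pU^i(r)$, which also equals $\dim U^i(r)[p]$. The exact sequence of pro-sheaves
$$0\to W_\bullet\Omega^r_{\log}\xrightarrow{p}W_\bullet\Omega^r_{\log}\to\Omega^r_{\log}\to0$$
then gives $\dim H^i(K(r)_k)=g^i+g^{i+1}$. By Proposition 2.3,
$$t^i(r)+t^{i+1}(r)=g^i+g^{i+1}\qquad\text{for all }i.$$
Both sequences vanish for $i\ll0$, so $t^i(r)=g^i$.

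By [BMS2, Thm 10.1 and its proof], the period map identifies the mod $p$ syntomic complex of weight $b$ on $X_{\text{ét}}$ with $\tau^{\le b}R\psi_*\mathbf Z/p(b)$. This settles $b=0$.

For $b\ge1$, trivialize Tate twists using $\varepsilon$. The map $\tau^{\le b-1}\to\tau^{\le b}$ then corresponds to multiplication by $\mu$. To describe it, let $\iota:N^{b-1}\to N^b$ be multiplication by $\xi$, so that $\alpha_b\iota\simeq\alpha_{b-1}$ and $\beta\iota\simeq\xi\beta$. The maps $\varphi^{-1}(\mu)\iota$ on $N^{b-1}$ and $\mu$ on $M$ define the required morphism $K(b-1)\to K(b)$.

Let $J$ be its cone. Then $J\otimes E$ is acyclic, and the $C$-points of $\mathcal H^{a+b}(J\otimes\mathbb D)$ are $H^a(X_k,R^b\psi_*\mathbf Z/p)$.

The two maps and the commutation homotopies are multiples of $\mu$ or $\varphi^{-1}(\mu)$. They vanish over $k$, so
$$J_k\simeq K(b)_k\oplus K(b-1)_k[1].$$
Apply Proposition 2.3 to $J$ and solve the same recursion. The size of $\mathcal H^i(J\otimes\mathbb D)$ is $t^i(b)+t^{i+1}(b-1)$. ∎

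**Proof of Corollary D.** The group $H^i(X,\mathbf Z/p(r))$ is finite exactly when $t^i(r)=0$. The group $U^i(r)$ is connected and killed by a power of $p$. So $\dim U^i(r)/pU^i(r)=0$ exactly when $U^i(r)=0$. This proves the first assertion. With Theorem C it also gives (1)$\Leftrightarrow$(3).

The groups $H^i(X,\mathbf Z_p(r))$ are derived $p$-complete. They are therefore all finitely generated exactly when all mod $p$ groups are finite. This gives (1)$\Leftrightarrow$(2). ∎

### Examples

**Nizioł's surface.** Let $X$ be an abelian surface with supersingular reduction. Its only nonzero domino number is $T^{0,2}=1$. Thus $H^3(X,\mathbf Z/p(1))$ has size one, and every other mod $p$ syntomic group is finite. The only infinite groups $H^a(X_k,R^b\psi_*\mathbf Z/p)$ occur for $(a,b)=(2,1)$ and $(0,2)$. This is the mod $p$ counterpart of the one-dimensional space found in [Ni, §7].

**Size is not determined by dimension.** For an abelian $g$-fold with supersingular reduction, $\mathcal H^3(\mathbb K(X,1))[1/p]$ has dimension $\binom g2$. Zhang [Zh] computes $U^3(1)$ up to isogeny. It is $\mathbb G_a^{\binom g2}$ in the superspecial case, and $W_{g-1}\times\dots\times W_1$ in his cyclic supergeneral family. By Theorem C, the size $t^3(1)$ is $\binom g2$ in the first case and $g-1$ in the second.

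**Infinite torsion invisible to the rational theory.** Let $p=2$, and let $Y$ be an Enriques surface over $k$ with $\operatorname{Pic}^\tau_Y=\alpha_2$. It has a lift $\mathcal Y$ over $\mathcal O_C$ [Li]. Put $X=\mathcal Y\times\mathcal Y$. Its rational cohomology is spanned by algebraic classes. By Theorem B(4), all its rational syntomic groups are finite-dimensional over $\mathbf Q_2$.

The projection $Y\times Y\to Y$ has a section. Its flat Leray spectral sequence therefore exhibits $H^1(Y,\alpha_2)=k$ as a subquotient of $H^2(Y\times Y,\mu_2)$. Hence $t^2(1)+t^3(1)>0$. So some $H^i(X,\mathbf Z_2(1))$ has infinite torsion subgroup.
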